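\documentclass{article}
\usepackage{amsmath,amssymb}

\title{Fixed points of correspondences and slopes of fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Let $f : S \to B$ be a relatively minimal fibration of a smooth complex projective surface in curves of genus $g \geq 2$, $K_f$ its relative canonical class and $\chi_f$ the degree of $f_* {\mathcal O} (K_f)$. Assume that the fibres of $f$ are reduced, for instance that $f$ is semistable. Given a smooth fibre $C$, let $\nu (C)$ be the least integer $d \geq 2$ such that $C$ is a cover of degree $d$ of another curve. We prove (Theorem~2) that
$$
K_f^2 \geq \left( 6 - \frac{72}{\log_2 \nu (C)} \right) \chi_f \, .
$$
Thus a complete curve in $\overline{\mathcal M}_g$ on which $\delta / \lambda > 6 + \varepsilon$ meets ${\mathcal M}_g$ only in covers of degree less than $2^{72/\varepsilon}$, whatever the genus. The constant $6$ is optimal. When the Jacobian of $C$ is simple, $\nu (C)$ is the gonality of $C$; in general it cannot be replaced by the gonality (\S~2.7).

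\smallskip

The slope $K_f^2 / \chi_f$ is at least $4 - 4/g$ (\cite{X}, \cite{CH}). A lower bound which grows with the gonality, under some genericity assumption, has long been expected (see \cite{BS}), and Stankova-Frenkel asked which special curves account for the large values of $\delta / \lambda$ \cite{St}. Sharp bounds are known for trigonal curves \cite{St}, double covers \cite{CS} and cyclic covers \cite{E1}, and for sufficiently general curves of gonality $4$ or $5$ (\cite{BZ}, \cite{P}). Bounds tending to $6$ hold when the fibres have maximal gonality and odd genus (\cite{HM}, \cite{Ko}). When one only excludes covers, the best bounds we know of are those of Lu and Zuo, which tend to $9/2$ (\cite{LZ1}, \cite{LZ2}). For fibrations with reduced fibres, Theorem~2 shows that covers of small degree are the only obstruction to reaching $6$. Du and Ling recently obtained the constant $6$ in a related problem, for surfaces with birational Albanese map \cite{DL}.

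\smallskip

The proof has two parts. The main one is an analog of the Margulis lemma: a correspondence of $C$ with many fixed points generates a finite equivalence relation of bounded degree (Theorem~1). It gives a lower bound for the Seshadri constant of the canonical class of $C \times C$ along the diagonal, an invariant which Hwang and To estimated by hyperbolic geometry \cite{HT}. This bound makes certain higher Gaussian maps (\cite{W}, \cite{BEL}) surjective. In the second part we take their determinants, in the spirit of \cite{CH}, and bound their order of vanishing on the boundary of $\overline{\mathcal M}_g$. The passage from stable fibres to reduced ones follows \cite{FJ} and \cite{E2}.

\section{Correspondences with many fixed points}

Let $C$ be a smooth connected complex projective curve of genus $g \geq 2$, and $\gamma = 2g-2$. Let $\Delta$ be the diagonal of $C \times C$ and $K$ the canonical class of that surface. If $U$ is a divisor on $C \times C$ we write $d_1 (U)$ and $d_2 (U)$ for its degrees over the two factors, so that $U \cdot K = \gamma \, (d_1 (U) + d_2 (U))$. Fix a real number $t \geq 2$. An irreducible curve $Z \subset C \times C$ will be called {\it $t$-special} when
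\begin{equation}
\label{special}
t \, Z \cdot \Delta \geq Z \cdot K \, .
\end{equation}

\bigskip

\noindent {\bf Theorem 1.} {\it Assume that $g \geq 16^t$ and that $C \times C$ contains a $t$-special curve. Then there is a morphism $\pi : C \to C'$ onto a smooth curve, of degree $d$ with $2 \leq d < 10^t$, such that all $t$-special curves are contained in $C \times_{C'} C$. The ramification divisor of $\pi$ has degree at least $2\gamma / t$.}

\bigskip

\noindent {\it Proof.} Since $\Delta^2 < 0$ and $\gamma > t$, neither the diagonal nor a fibre of a projection is $t$-special. Let $Z$ be a non-empty finite union of $t$-special curves which all have the same ratio $q = d_1 / d_2$, and suppose that $q \geq 1$.

\smallskip

For $r \geq 1$ let $Y_r \subset C^{r+1}$ be the scheme of sequences $(x_0 , \ldots , x_r)$ such that each pair $(x_{i-1} , x_i)$ lies on the reduced curve $Z + \Delta$. Both projections of $Z + \Delta$ are finite, flat and generically \'etale, so the same is true of each coordinate $x_i : Y_r \to C$. In particular $Y_r$ is a reduced curve. Let $V_r \subset C \times C$ be its image by $(x_0 , x_r)$, viewed as a reduced divisor, and $V_0 = \Delta$. Then $V_{r-1} \subset V_r$, and we put $U_r = V_r - V_{r-1}$. We shall bound $U_r \cdot V_{r-1}$ from below and from above.

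\smallskip

Let $D$ be a component of $U_r$ and $Y$ a component of $Y_r$ which maps onto $D$. Any component of $Y_r$ on which $x_{i-1} = x_i$ for some $i$ maps into $V_{r-1}$. Therefore each $(x_{i-1} , x_i)$ maps $Y$ onto a component of $Z$. We claim the following inequality of divisors on the normalization of $Y$:
\begin{equation}
\label{length}
(x_0 , x_r)^* \, V_{r-1} \geq \sum_{i=1}^r (x_{i-1} , x_i)^* \, \Delta \, .
\end{equation}
It expresses, with multiplicities, that a path can be shortened at every step where it is stationary. Its proof is a special case of the formula for the ideal linked to a complete intersection \cite{PS}.

\smallskip

In the local ring of $C^{r+1}$ at a point of $Y$, let $z_i$ and $h_i$ be equations of $Z$ and $\Delta$ in the variables $(x_{i-1} , x_i)$, and $F$ an equation of $V_{r-1}$ in the variables $(x_0 , x_r)$. The $z_i$ are not units. The ideal $J = (h_1 z_1 , \ldots , h_r z_r)$ of $Y_r$ is radical. On each component of $Y_r$ either $z_j$ vanishes, or $h_j$ vanishes and then so does $F$. Hence $F z_j \in J$ for all $j$. Let us show by induction on $j$ that
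$$
F \in J + (h_1 \cdots h_j) \, .
$$
If $F \equiv h_1 \cdots h_{j-1} F'$ modulo $J$, then $h_1 \cdots h_{j-1} \, z_j \, F' \in J$. Now, when $ab , c_2 , \ldots , c_r$ is a regular sequence in a noetherian local ring, $a$ is not a zero divisor modulo the $c_i$, so $aw \in (ab , c_2 , \ldots , c_r)$ implies $w \in (b , c_2 , \ldots , c_r)$. We apply this with $a = h_1 , \ldots , h_{j-1}$, and finally with $a = z_j$. At each stage the sequence consists of $r$ non-units which define a curve, so it is regular in any order. We obtain
$$
F' \in (z_1 , \ldots , z_{j-1} , h_j , h_{j+1} z_{j+1} , \ldots , h_r z_r) \, ,
$$
and multiplying by $h_1 \cdots h_{j-1}$ completes the induction. Since $J$ vanishes on $Y$, the restriction of $F$ to $Y$ is divisible by $h_1 \cdots h_r$. This proves (\ref{length}).

\smallskip

Let $\mu_i$ be the degree of $x_i$ on $Y$ and $e$ the degree of $Y \to D$. We have $\mu_{i-1} = q \, \mu_i$, $\mu_0 = e \, d_1 (D)$ and $\mu_r = e \, d_2 (D)$, so that $d_1 (D) = q^r d_2 (D)$. By (\ref{special}), the divisor $(x_{i-1} , x_i)^* \Delta$ has degree at least $\gamma (\mu_{i-1} + \mu_i) / t$. Hence (\ref{length}) gives
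$$
e \, D \cdot V_{r-1} \geq \frac{\gamma}{t} \sum_{i=1}^r (\mu_{i-1} + \mu_i) = \frac{\gamma}{t} \sum_{i=1}^r (\mu_i + \mu_{r-i}) \, .
$$
The last sum is at least $\mu_0 + \mu_r$. It is also at least $2r \sqrt{\mu_0 \mu_r}$, because $\mu_i \, \mu_{r-i} = \mu_0 \, \mu_r$. Put
$$
u_i = d_i (U_r) \, , \qquad v_i = d_i (V_{r-1}) \, , \qquad I = U_r \cdot V_{r-1} \, .
$$
Note that $v_1 \geq v_2$, since $q \geq 1$. All components of $U_r$ have the same ratio $d_1 / d_2$, so by adding their contributions we get
\begin{equation}
\label{lower}
I \geq \frac{\gamma}{t} \, (u_1 + u_2) \qquad \mbox{and} \qquad I \geq \frac{2 r \gamma}{t} \, \sqrt{u_1 u_2} \, .
\end{equation}

\smallskip

We turn to the upper bound. By the inequality of Castelnuovo and Severi (\cite{H}, Ex.~V.1.9), the bilinear form
$$
\langle U , V \rangle = d_1 (U) \, d_2 (V) + d_2 (U) \, d_1 (V) - U \cdot V
$$
is positive semi-definite. If $D$ is an irreducible curve which dominates both factors, the formulae of adjunction and of Hurwitz give $D^2 + D \cdot K \geq \gamma \, d_1 (D)$, that is $D^2 \geq - \gamma \, d_2 (D)$. As $U_r$ and $V_{r-1}$ are reduced, it follows that $U_r^2 \geq - \gamma \, u_2$ and $V_{r-1}^2 \geq - \gamma \, v_2$. The Cauchy--Schwarz inequality then yields
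\begin{equation}
\label{upper}
(I - u_1 v_2 - u_2 v_1)^2 \leq (\gamma \, u_2 + 2 u_1 u_2) (\gamma \, v_2 + 2 v_1 v_2) \, .
\end{equation}

\smallskip

Let $N = 10^t / (4t)$. We have $\gamma \geq 16^t \geq t \, 10^t = 4 t^2 N$. Suppose that $v_1 \leq N$ and $U_r \neq 0$. Then $v_1 / \gamma \leq 1/(4t^2)$ and, using (\ref{lower}) and $t \geq 2$, we find
$$
u_1 v_2 + u_2 v_1 \leq \frac{t \, v_1}{\gamma} \, I \leq \frac{I}{8} \, , \qquad \gamma \, v_2 + 2 v_1 v_2 \leq \frac{9}{8} \, \gamma \, v_1 \, , \qquad 2 u_1 u_2 \leq \frac{t^2 I^2}{2 \gamma^2} \, .
$$
So (\ref{upper}) implies
$$
\frac{49}{64} \, I^2 \leq \frac{9}{8} \, \gamma^2 u_2 \, v_1 + \frac{9}{64} \, I^2 \, ,
$$
{\it i.e.} $I^2 \leq \frac{9}{5} \gamma^2 u_2 \, v_1$. Comparing with the second inequality in (\ref{lower}) we get
$$
u_1 \leq \frac{t^2}{2r^2} \, v_1 \, ,
$$
which is also true when $U_r = 0$. Since $d_1 (V_0) = 1$, we conclude by induction on $r$ that
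\begin{equation}
\label{growth}
d_1 (V_r) \leq \prod_{j=1}^r \left( 1 + \frac{t^2}{2j^2} \right) < \frac{\sinh (\pi t / \sqrt 2)}{\pi t / \sqrt 2} < N \, .
\end{equation}
Here we used Euler's product for $\sinh$ and the inequalities $\pi / \sqrt 2 < \log 10$ and $\pi \sqrt 2 > 4$.

\smallskip

By (\ref{growth}), $V_r$ is equal to a fixed curve $V$ when $r$ is large. Its degree $d = d_1 (V)$ satisfies $2 \leq d < N$, and the relation defined by $V$ on $C$ is reflexive and transitive. Let $x$ be a general point of $C$ and $y \in V(x)$. The sets $V(y) \subset V(x)$ both have $d$ elements, so they are equal. Therefore the morphism $x \mapsto V(x)$ from $C$ to its $d$-th symmetric product has the sets $V(x)$ as general fibres. If $C'$ is the normalization of its image, we obtain a morphism $\pi : C \to C'$ of degree $d$ such that $V = C \times_{C'} C$. Every component of this fibre product has $d_1 = d_2$, so $q = 1$.

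\smallskip

Applying the above to a single curve, after exchanging the factors if necessary, we see that every $t$-special curve has $d_1 = d_2$. So $Z$ may be any finite union of $t$-special curves. By (\ref{growth}) there are fewer than $N$ of them, and we take for $Z$ the union of all. Finally, by Hurwitz's formula, the ramification divisor of $\pi$ has degree $(V - \Delta) \cdot \Delta$, and this is at least $Z \cdot \Delta \geq 2 \gamma / t$. \hfill $\Box$

\bigskip

\noindent {\bf Corollary.} {\it Assume that $g \geq 16^t$, and that $C$ has no morphism onto a smooth curve of degree less than $10^t$ whose ramification divisor has degree at least $2 \gamma / t$. Then $K - \tau \Delta$ is ample for every rational number $\tau$ with $0 < \tau \leq t$.}

\bigskip

\noindent {\it Proof.} By Theorem~1 there is no $t$-special curve, so $K - \tau \Delta$ has positive degree on every irreducible curve. Its self-intersection $\gamma (2 \gamma - 4 \tau - \tau^2)$ is positive, and we apply the criterion of Nakai. \hfill $\Box$

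\section{Slopes of fibrations}

\subsection{}

Let $S$ be a smooth complex projective surface, $B$ a smooth projective curve and $f : S \to B$ a morphism whose general fibre is a smooth connected curve of genus $g \geq 2$. We assume that no fibre contains a $(-1)$-curve. Let $\bar S \to B$ be the relative canonical model, obtained by contracting the $(-2)$-curves in the fibres. {\it We assume that the fibres of $\bar S \to B$ are reduced.} This is the case when those of $f$ are.

\smallskip

Let $\omega_f = {\mathcal O} (K_f)$ be the relative dualizing sheaf. The numbers $K_f^2$ and $\chi_f = \deg f_* \omega_f$ are non-negative, and the Riemann--Roch theorem gives
\begin{equation}
\label{RR}
\deg f_* \omega_f^n = \chi_f + \binom{n}{2} K_f^2 \, , \qquad n \geq 1 \, .
\end{equation}
By a theorem of Kawamata \cite{Ka}, the vector bundles $f_* \omega_f^n$ are nef. They do not change when $S$ is replaced by $\bar S$.

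\subsection{}

For a smooth curve $C$, recall that $\nu (C)$ is the least degree $d \geq 2$ of a morphism from $C$ onto a smooth curve.

\bigskip

\noindent {\bf Theorem 2.} {\it Let $f$ be as in \S~2.1 and let $C$ be any smooth fibre of $f$.

\smallskip

\noindent {\rm i)} If $t \geq 2$, $g \geq 16^t$ and
$$
K_f^2 < \left( 6 - \frac{18}{t} \right) \chi_f \, ,
$$
then $C$ has a morphism onto a smooth curve, of degree less than $10^t$, whose ramification divisor has degree at least $(4g-4)/t$.

\smallskip

\noindent {\rm ii)} For every $g \geq 2$ we have}
$$
K_f^2 \geq \left( 6 - \frac{72}{\log_2 \nu (C)} \right) \chi_f \, .
$$

\subsection{}

The proof takes place on the stack ${\mathcal U}_g$ of connected reduced projective curves of arithmetic genus $g$ which are local complete intersections and have an ample dualizing sheaf. Such curves have unobstructed deformations, so ${\mathcal U}_g$ is smooth. It contains $\overline{\mathcal M}_g$ as an open substack, and the complement has codimension at least two (\cite{E2}, Theorem~1.2). The surface $\bar S$ has only rational double points, so it defines a morphism $B \to {\mathcal U}_g$. When $f$ is semistable this morphism lands in $\overline{\mathcal M}_g$, and ${\mathcal U}_g$ is not needed.

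\smallskip

For $n \geq 1$ let $E_n$ be the direct image on ${\mathcal U}_g$ of the $n$-th power of the relative dualizing sheaf of the universal curve. It is a vector bundle and its formation commutes with base change. Let $\lambda_n = \det E_n$. If $\delta$ is the boundary divisor of $\overline{\mathcal M}_g$, there is an isomorphism
\begin{equation}
\label{mumford}
{\mathcal O} (\delta) \simeq \lambda_1^{13} \otimes \lambda_2^{-1}
\end{equation}
on $\overline{\mathcal M}_g$ (\cite{M}, Theorem~5.10).

\subsection{}

Fix integers $m \geq 2$ and $j \geq 1$. Over ${\mathcal M}_g$, consider the vector bundle $P$ whose fibre at a curve $C$ is the space of sections of ${\mathcal O} (mK)$ on the subscheme $j \Delta$ of $C \times C$. Let $\rho$ be its rank. We filter $P$ by the order of vanishing along $\Delta$. The conormal bundle of $\Delta$ is $\omega_C$, and $H^1 (C , \omega_C^n) = 0$ for $n \geq 2$, so the successive quotients are the bundles $E_{2m+i}$, $0 \leq i < j$.

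\smallskip

Restriction to $j \Delta$ is a map $E_m \otimes E_m \to P$. Its $\rho$-th exterior power is a homomorphism
$$
\varphi : \Lambda^{\rho} (E_m \otimes E_m) \to \bigotimes_{i=0}^{j-1} \lambda_{2m+i}
$$
over ${\mathcal M}_g$. It is non-zero at $C$ as soon as
\begin{equation}
\label{vanish}
H^1 (C \times C , {\mathcal O} (mK - j \Delta)) = 0 \, .
\end{equation}

\subsection{}

We claim that $\varphi$ extends to $\overline{\mathcal M}_g$ and vanishes along each component of $\delta$ to order at least
$$
c = \sum_{i=0}^{j-1} \binom{i+1}{2} = \binom{j+1}{3} \, .
$$
It is enough to check this on a general curve transverse to such a component. So let $R$ be the local ring of a smooth curve at a point, with uniformizer $s$, and $X \to {\rm Spec} \, R$ a stable curve such that $X$ is regular and the special fibre has exactly one node. Let $\omega$ be the relative dualizing sheaf and ${\mathfrak m} \subset {\mathcal O}_X$ the ideal of the node. We write $E_n$ for $H^0 (X , \omega^n)$.

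\smallskip

Let $\sigma \in E_m \otimes_R E_m$ be a section which vanishes to order at least $i$ along the diagonal of the generic fibre. Its term of order $i$ is a section $\sigma_i$ of $\omega^{2m+i}$, regular wherever $X$ is smooth over $R$. We first show that
\begin{equation}
\label{node}
\sigma_i \in H^0 (X , {\mathfrak m}^i \, \omega^{2m+i}) \, .
\end{equation}
Choose analytic coordinates $x,y$ at the node such that $s = xy$, and trivialize $\omega$ by $dx/x$. Then $\sigma$ is given by a convergent power series $h(x,y,x',y')$, restricted to the threefold $xy = x'y'$. Put
$$
H(x,y,u) = h(x , y , ux , u^{-1} y) \, .
$$
Where $xy \neq 0$, the function $u-1$ is an equation of the diagonal, and its class in the conormal bundle is $dx/x$. So $H$ is divisible by $(u-1)^i$, and $\sigma_i$ is the value of $H / (u-1)^i$ at $u = 1$. The coefficient of $x^a y^b$ in $H$ is a Laurent polynomial in $u$ with exponents between $-b$ and $a$. It vanishes to order at least $i$ at $u=1$, so it is zero when $a+b < i$. This proves (\ref{node}).

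\smallskip

Next we compute the colength of the module in (\ref{node}). Put $n = 2m+i$. Let $\tilde X$ be the blow-up of $X$ at the node and $\Sigma$ the exceptional curve. Let $\Gamma \subset \tilde X$ be the strict transform of a component of the special fibre of $X$. Since that fibre is stable and has only one node, $\Gamma$ has genus $g_{\Gamma} \geq 1$. Therefore
$$
\omega \cdot \Gamma = 2 g_{\Gamma} - 2 + \Sigma \cdot \Gamma \geq \Sigma \cdot \Gamma \, .
$$
As $n - 1 \geq i+1$, the divisor $(n-1) \, \omega - (i+1) \, \Sigma$ is nef and big over $R$. The relative canonical class of $\tilde X$ is $\omega + \Sigma$, so the relative Kawamata--Viehweg vanishing theorem gives
$$
H^1 (X , {\mathfrak m}^i \, \omega^n) = H^1 (\tilde X , \omega^n (- i \Sigma)) = 0 \, .
$$
It follows that the colength of $H^0 (X , {\mathfrak m}^i \, \omega^n)$ in $E_n$ is the length $\binom{i+1}{2}$ of ${\mathcal O}_X / {\mathfrak m}^i$.

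\smallskip

Now let $M$ be the image of $E_m \otimes_R E_m$ in the generic fibre of $P$, with the induced filtration. If $M$ has rank less than $\rho$, then $\varphi$ is zero on ${\rm Spec} \, R$. Otherwise the $i$-th graded piece of $M$ is a lattice in the generic fibre of $E_{2m+i}$. By (\ref{node}) it is contained in $E_{2m+i}$, with colength at least $\binom{i+1}{2}$. Hence $\det M$, which is the image of $\varphi$, is contained in $s^c \bigotimes_i \lambda_{2m+i}$. The claim is proved.

\subsection{}

By \S~2.5 and (\ref{mumford}), $\varphi$ defines on $\overline{\mathcal M}_g$ a homomorphism
$$
\Lambda^{\rho} (E_m \otimes E_m) \to L = (\lambda_1^{-13} \otimes \lambda_2)^c \otimes \bigotimes_{i=0}^{j-1} \lambda_{2m+i} \, .
$$
Both sides are vector bundles on the smooth stack ${\mathcal U}_g$, and the complement of $\overline{\mathcal M}_g$ has codimension at least two. So this homomorphism extends to ${\mathcal U}_g$, and we can pull it back to $B$.

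\smallskip

Let $C$ be a smooth fibre of $f$, and suppose that $K - \tau \Delta$ is ample on $C \times C$ for some rational number $\tau > 0$. Take $m$ large and divisible and $j = \tau m$. Then (\ref{vanish}) holds by Serre's theorem, so the homomorphism is not zero on $B$. Its source is nef, being an exterior power of a tensor product of nef bundles. Therefore $L$ has non-negative degree on $B$. By (\ref{RR}) this reads
$$
\binom{j+1}{3} (12 \chi_f - K_f^2) \leq \sum_{i=0}^{j-1} \left( \chi_f + \binom{2m+i}{2} K_f^2 \right) \, .
$$
Dividing by $m^3 / 6$ and letting $m$ go to infinity we obtain
$$
\tau^3 (12 \chi_f - K_f^2) \leq ((\tau + 2)^3 - 8) \, K_f^2 \, ,
$$
and hence
\begin{equation}
\label{slope}
K_f^2 \geq \frac{6 \tau^2}{\tau^2 + 3 \tau + 6} \, \chi_f \geq \left( 6 - \frac{18}{\tau} \right) \chi_f \, .
\end{equation}

\smallskip

Suppose that $g \geq 16^t$ and that $C$ has no morphism as in Theorem~2~i). By the Corollary of Theorem~1, (\ref{slope}) holds for all positive rational $\tau \leq t$, hence also for $\tau = t$. This proves i).

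\smallskip

To prove ii), put $t = \frac{1}{4} \log_2 \nu (C)$. If $t \leq 3$ there is nothing to prove. Otherwise, since the gonality of $C$ is at most $g$, we have $g \geq \nu (C) = 16^t > 10^t$. So $C$ has no morphism as in i), and $K_f^2 \geq (6 - 18/t) \, \chi_f$. \hfill $\Box$

\subsection{}

The constant $6$ in Theorem~2 cannot be increased. Indeed a Lefschetz pencil of plane curves of degree $d \geq 4$ gives a semistable fibration with
$$
K_f^2 = 3 (d-1)(d-3) \qquad \mbox{and} \qquad \chi_f = (d-1)(d-2)/2 \, ,
$$
so its slope is $6 - 6/(d-2)$. The monodromy of the pencil is Zariski dense in the symplectic group (\cite{D}, 4.4.1). A very general fibre $C$ therefore has a simple Jacobian, and $\nu (C)$ is its gonality $d-1$.

\smallskip

Nor can $\nu (C)$ be replaced by the gonality, as the cyclic covers studied in \cite{E1} show. Fix $k \geq 2$ and a curve $C'$ of genus $g'$. Let $A$ be a line bundle of large degree $a$ on $C'$, and $S$ the cyclic cover of degree $k$ of $C' \times {\mathbb P}^1$ branched along a general divisor of $A^k \boxtimes {\mathcal O} (k)$. The fibration $f : S \to {\mathbb P}^1$ is relatively minimal, its fibres are reduced, and
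$$
K_f^2 = 2k(k-1) (2g' - 2 + (k-1) a) \, , \qquad \chi_f = \sum_{i=1}^{k-1} i \, (ia + g' - 1) \, .
$$
When $a$ goes to infinity the slope tends to $6 - 6/(2k-1)$. The gonality of the smooth fibres is at least that of $C'$, which can be arbitrarily large.

\smallskip

We do not know whether the error term in Theorem~2~ii) can be improved to $O(1/\nu (C))$; the first example shows that this would be best possible. We have also not treated fibrations whose relative canonical model has a non-reduced fibre. For these, Theorem~2 applies only after semistable reduction.

\end{document}
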